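\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\setenumerate{noitemsep, topsep=0pt}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\tH}{\textnormal{H}}
\newcommand{\Hscc}{\tH_1^{\textnormal{scc}}}
\newcommand{\Hnk}{\tH_1^{\theta\neq1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}

\title{Bounded simple closed curve homology, inert towers\\ and the growth of non-kernel homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lifts of simple closed curves can fail to span the rational homology of a finite cover of a surface. We show that their span need not grow at all: every surface of genus at least two has a tower of unbranched covers, with systole tending to infinity, in which this span has bounded dimension. For the curves outside the kernel of an arbitrary finite quotient $Q$, the slowest possible growth in terms of the degree $D$ is exactly of order $D^{1-1/\omega}$, where $\omega$ is the number of primes dividing $|Q|$. In normal covers the span of lifts of simple closed curves must grow, but we construct cofinal towers in which it has density zero. The main tool is an interpolation theorem, which prescribes the values of a cohomology class on lifts of curves modulo a prime power.
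\end{abstract}

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be an orientable surface of genus $g\geq2$ with $n\geq0$ punctures, and write $\pi=\pi_1\Sigma$. All covers in this article are finite, connected and unbranched. The \emph{simple closed curve homology} of a cover $Y\to\Sigma$ is the subspace
\[
\Hscc(Y;\Q)\subseteq\tH_1(Y;\Q)
\]
spanned by the components of preimages of simple closed curves on $\Sigma$. To measure lengths, we replace the punctures with boundary components and fix a hyperbolic metric with geodesic boundary. We call a loop \emph{essential} if it is not null-homotopic. The \emph{systole} of $Y$ is the least length of an essential loop on $Y$.

Klukowski \cite{Klu} proved that for each odd prime $r$ there is a cover of $r$-power degree in which $\Hscc$ is a proper subspace. Our main result replaces ``proper'' with ``of bounded dimension''.

\begin{theorem}\label{thm:scc}
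For any $g\geq2$, $n\geq0$ and any prime $r$, there is an infinite tower
\[
\Sigma_{g,n}=S_0\longleftarrow S_1\longleftarrow S_2\longleftarrow\cdots
\]
of cyclic covers of degree $r$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The dimension of $\Hscc(S_k;\Q)$ is eventually constant.
\item The number of components in the preimage in $S_k$ of an essential simple closed curve is bounded independently of the curve and of $k$.
\item The systole of $S_k$ tends to infinity.
\end{enumerate}
\end{theorem}

For comparison, $\dim\tH_1(S_k;\Q)>r^k$.

March\'e \cite{Mar} and Looijenga \cite{Loo} asked whether $\Hscc$ is always the whole homology. It is so for abelian covers, by Farb and Hensel \cite{FH}. Y\"uksel \cite{Yuk} recently observed that it is also so for covers which extend over a handlebody, using the theorem of Boggi, Putman and Salter \cite{BPS} that $\Hscc$ is a symplectic subspace. With integral coefficients, counterexamples were found by Koberda and Santharoubane \cite{KS} and by Irmer \cite{Irm}. With rational coefficients they are due to Malestein and Putman \cite{MP} for $n\geq1$, to Markovi\'c and To\v{s}i\'c \cite{MT} for the closed surface of genus two, and to Klukowski in general. The constructions of \cite{MP,Klu}, which are the closest to ours, produce a representation of the deck group that does not occur in $\Hscc$. Our concern is instead the size of $\Hscc$ itself.

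\subsection{Growth of non-kernel homology}

Let $Y\to\Sigma$ correspond to a subgroup $R\leq\pi$. An \emph{elevation} of $x\in\pi$ is a loop $y^m$ on $Y$, where $y$ is a conjugate of $x$ and $m\geq1$ is minimal with $y^m\in R$. Elevations are counted up to the choice of basepoint, so they correspond to the cycles of $x$ on a fibre. For a conjugation-invariant set $\cO\subseteq\pi$, let $\tH_1^{\cO}(Y;\Q)$ be the span of the elevations of its elements. When $\cO=\pi\setminus\ker\theta$ for a quotient $\theta\colon\pi\to Q$, this is the \emph{non-kernel homology} $\Hnk(Y;\Q)$ of \cite{Klu}.

Klukowski showed that $\Hnk$ can be proper when $Q$ is solvable of odd order, and asked about arbitrary finite $Q$. For every finite $Q$ we find its least possible order of growth.

\begin{theorem}\label{thm:growth}
Let $\theta\colon\pi\to Q$ be a nontrivial finite quotient, and let $\omega$ be the number of primes dividing $|Q|$.
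\begin{enumerate}[label=(\arabic*)]
\item Every cover $Y\to\Sigma$ of degree $D$ satisfies $\dim\Hnk(Y;\Q)\geq D^{1-1/\omega}$.
\item There are a constant $C$ and a tower of covers $Y_k\to\Sigma$ of degrees $D_k$, with systole tending to infinity, such that $\dim\Hnk(Y_k;\Q)\leq CD_k^{1-1/\omega}$. All prime factors of $D_k$ divide $|Q|$.
\end{enumerate}
In particular, $\Hnk$ has bounded dimension along some infinite sequence of covers if and only if $|Q|$ is a prime power.
\end{theorem}

\subsection{Normal covers}

The covers $S_k\to\Sigma$ in Theorem \ref{thm:scc} cannot all be normal.

\begin{proposition}\label{prop:normal_lower}
Every normal cover $Y\to\Sigma$ of degree $D$ satisfies $\dim\Hscc(Y;\Q)\geq D^{1/3}$.
\end{proposition}

Nevertheless, even in normal covers the span can be a negligible part of the homology.

\begin{theorem}\label{thm:normal}
Let $\theta\colon\pi\to Q$ be a nontrivial finite quotient and let $\varepsilon>0$. There is a normal cover $Y\to\Sigma$ with $\pi_1Y\leq\ker\theta$ and
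\[
\dim\Hnk(Y;\Q)<\varepsilon\dim\tH_1(Y;\Q).
\]
All prime factors of its degree divide $|Q|$.
\end{theorem}

\begin{corollary}\label{cor:cofinal}
There is a tower of normal covers $Y_k\to\Sigma$, eventually factoring through every cover of $\Sigma$, such that
\[
\frac{\dim\Hscc(Y_k;\Q)}{\dim\tH_1(Y_k;\Q)}\longrightarrow0
\qquad\text{and}\qquad
\frac{\dim\Hnk(Y_k;\Q)}{\dim\tH_1(Y_k;\Q)}\longrightarrow0
\]
for every finite quotient $\theta$. For each prime $r$, the same holds within the class of normal covers and quotients of $r$-power order.
\end{corollary}

The proofs of Theorem \ref{thm:scc} and Corollary \ref{cor:cofinal} apply equally to any finite union of $\textnormal{Aut}(\pi)$-orbits of nontrivial elements. An example is the set of essential curves with at most a given number of self-intersections.

\subsection{Outline and organisation}

Suppose that a cover carries an integral cohomology class whose value on every elevation of a simple closed curve is prime to $r$. Then the cyclic covers of $r$-power degree defined by this class create no new elevations. Only the reduction of the class modulo $r$ matters for this, which leaves enough freedom to increase the systole. For normal covers we must control the values of a class on elevations modulo a high power of $r$.

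Both kinds of classes come from objects we call \emph{interpolants} (Definition \ref{def:interpolant}). In Section \ref{sec:covers} we deduce all the results above from their existence. In Section \ref{sec:interpolants} we construct them, first for free groups and then for surface groups. Section \ref{sec:comments} discusses intermediate growth rates and what remains open for normal covers.

\section{Covers in which elevations span a small subspace}\label{sec:covers}

Below, $\Pi$ denotes either a free group of finite rank or the fundamental group of a closed orientable surface of genus at least two. Finite-index subgroups of $\Pi$ are of the same kind. Their abelianisations are free, so their homomorphisms to $\Z/m$ lift to $\Z$.

\subsection{Primitivity of elevations and interpolants}

For a prime $r$, an element of $\Pi$ is \emph{$r$-primitive} if it is nonzero in $\tH_1(\Pi;\F_r)$. The following is a variant of the stability lemma in \cite[Section 2.1]{Klu}.

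\begin{lemma}\label{lmm:primitive}
Let $N\triangleleft\Pi$ have finite index. If the order $m$ of $x$ in $\Pi/N$ is divisible by $r$, then $x^m$ is $r$-primitive in $N$.
\end{lemma}

\begin{proof}
The homomorphism $\langle x\rangle N\to\Z/m$ which kills $N$ and sends $x$ to $1$ has a lift $\psi\colon\langle x\rangle N\to\Z$. Then $\psi/m$ is a homomorphism $N\to\Z$. Its value on $x^m$ is $\psi(x)\equiv1\pmod r$.
\end{proof}

\begin{definition}[interpolant]\label{def:interpolant}
Let $e$ be a function from the $r$-primitive elements of $\Pi$ to $\Z/r^s$. An \emph{interpolant} for $e$ is a triple $(N,q,\phi)$, where $N\triangleleft\Pi$ has $r$-power index, $q$ is a power of $r$, and $\phi\colon N\to\Z$ is a homomorphism, such that
\begin{enumerate}[label=(\alph*)]
\item $x^q\in N$ for every $x\in\Pi$;
\item $\phi(x^q)\equiv e(x)\pmod{r^s}$ for every $r$-primitive $x\in\Pi$.
\end{enumerate}
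\end{definition}

We can replace $N$ by the intersection of its finitely many images under $\textnormal{Aut}(\Pi)$. So we may always assume that $N$ is characteristic.

A function with an interpolant is \emph{homogeneous}, meaning that $e(x^t)=te(x)$ for all integers $t$ prime to $r$. It is also \emph{continuous}, meaning that $e(x)$ depends only on the image of $x$ in some finite $r$-group quotient of $\Pi$. For free groups there is no other obstruction.

\begin{proposition}\label{prop:free}
If $\Pi$ is free, then every continuous homogeneous function with values in $\Z/r^s$ has an interpolant.
\end{proposition}

\begin{proposition}\label{prop:surface}
If $\Pi$ is a closed surface group, then every homogeneous function with values in $\Z/r^s$ which depends only on the class in $\tH_1(\Pi;\Z/r^s)$ has an interpolant.
\end{proposition}

These statements hold for all primes $r$ and all $s\geq1$. For $\F_r$-valued functions on $\tH_1(\Pi;\F_r)$ they are essentially due to Malestein and Putman \cite{MP} in the free case, and to Klukowski \cite{Klu} in the closed case with $r$ odd. We prove them in Section \ref{sec:interpolants}, and assume them until then.

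\subsection{Inert towers and proof of Theorem \ref{thm:scc}}

Fix a nonempty conjugation-invariant set $\cO\subseteq\pi$ and a cover $Y\to\Sigma$. An \emph{$r$-detector} for $\cO$ is a class $\phi\in\tH^1(Y;\Z)$ whose value on each elevation of each element of $\cO$ is prime to $r$. A further cover $Y'\to Y$ is \emph{inert} for $\cO$ if each such elevation acts transitively on the fibre of $Y'\to Y$. A composite of two covers is inert if and only if both of them are.

\begin{lemma}\label{lmm:transfer}
If $Y'\to Y$ is inert, then $\tH_1^{\cO}(Y';\Q)\cong\tH_1^{\cO}(Y;\Q)$.
\end{lemma}

\begin{proof}
Each elevation to $Y$ is covered by exactly one elevation to $Y'$, whose homology class is its transfer. The transfer map $\tH_1(Y;\Q)\to\tH_1(Y';\Q)$ is injective.
\end{proof}

Given a finite quotient $\theta\colon\pi\to Q$ and a prime $r$ dividing $|Q|$, put
\[
\cO_r=\{x\in\pi\mid\text{the order of }\theta(x)\text{ is divisible by }r\}.
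\]
The union of these sets is $\pi\setminus\ker\theta$.

\begin{lemma}\label{lmm:detector}
There is a normal cover $Y\to\Sigma$ which carries an $r$-detector for $\cO_r$ for each prime $r$ dividing $|Q|$. All prime factors of its degree divide $|Q|$.
\end{lemma}

\begin{proof}
Let $\Pi=\ker\theta$. For each $r$ choose a basis of $\tH_1(\Pi;\F_r)$, and let $e_r(y)\in\F_r^\times$ be the first nonzero coordinate of an $r$-primitive element $y$. This function is homogeneous, so it has an interpolant $(N_r,q_r,\phi_r)$ with $N_r$ characteristic in $\Pi$. Let $Y$ correspond to $N=\bigcap_rN_r$, and put $q=\prod_rq_r$.

Take $x\in\cO_r$, and let $m$ be the order of $\theta(x)$. By Lemma \ref{lmm:primitive}, $y=x^m$ is $r$-primitive in $\Pi$. We have $y^q\in N$ and
\[
\phi_r(y^q)\equiv(q/q_r)\,e_r(y)\not\equiv0\pmod r.
\]
Since $y^q$ is a power of the least positive power of $x$ in $N$, the restriction of $\phi_r$ to $N$ is an $r$-detector.
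\end{proof}

\begin{lemma}\label{lmm:step}
Suppose that $Y$ carries an $r$-detector for $\cO$, and let $E$ be a finite set of nonzero classes in $\tH_1(Y;\Z)$. There is an inert cyclic cover $Y'\to Y$, of $r$-power degree greater than one, whose monodromy is nontrivial on every class in $E$. Moreover, $Y'$ again carries an $r$-detector.
\end{lemma}

\begin{proof}
If $\phi$ is an $r$-detector, then so is every element of $\phi+r\tH^1(Y;\Z)$. This coset does not lie in a finite union of hyperplanes, so we may assume that $\phi$ has no zeros on $E$. Choose a power $M>1$ of $r$ with $M>|\phi(v)|$ for all $v\in E$. As $\cO$ is nonempty, $\phi$ is onto modulo $M$. Let $p\colon Y'\to Y$ be the associated cyclic cover.

An elevation $\gamma$ on $Y$ acts on the fibre $\Z/M$ by adding the unit $\phi(\gamma)$, so $p$ is inert. The class $\phi'=p^*\phi/M$ is integral, and $\phi'(\gamma^M)=\phi(\gamma)$. Hence $\phi'$ is an $r$-detector.
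\end{proof}

\begin{proposition}\label{prop:tower}
If $Y$ carries an $r$-detector for $\cO$, then there is an infinite tower of inert cyclic covers of degree $r$ over $Y$ whose systole tends to infinity.
\end{proposition}

\begin{proof}
Let $\ell$ be the systole of $Y$. There are finitely many closed geodesics of length $\ell$. All of them are simple, since a self-intersection would give a shorter essential loop. We show that two applications of Lemma \ref{lmm:step} increase the systole.

\textbf{First application.} Let $c$ be a null-homologous closed geodesic of length $\ell$ in the interior of $Y$. It separates $Y$ into two pieces of negative Euler characteristic. Each piece has positive genus or contains at least two boundary components of $Y$. In either case it contains a loop which is nonzero in $\tH_1(Y;\Z)$. Let $E$ consist of one such class for each side of each such $c$, and let $Y'\to Y$ be the resulting cover.

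The cover is abelian, so $c$ lifts with degree one. Each component of the complement of the preimage of $c$ covers a side of $c$ with degree at least two, so it is adjacent to at least two lifts of $c$. Thus the dual graph of these lifts has all valences at least two, and contains a cycle. The deck group acts transitively on its edges, so every edge lies on a cycle. Therefore every lift of $c$ is non-separating.

A boundary geodesic is null-homologous only if it is the whole of $\partial Y$. In that case $Y'$ has at least two boundary components, and each is nonzero in homology. Finally, lifts of homologically nontrivial loops are homologically nontrivial. We conclude that no closed geodesic of length $\ell$ on $Y'$ is null-homologous.

\textbf{Second application.} Now take $E$ to be the set of classes of closed geodesics of length $\ell$ on $Y'$. None of these geodesics has a closed lift to the resulting cover $Y''$. So the systole of $Y''$ is greater than $\ell$.

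Since $Y''$ carries an $r$-detector, we can repeat the process indefinitely. The systoles are lengths of closed geodesics on $\Sigma$, and only finitely many such lengths lie below any bound. Hence the systoles tend to infinity. To finish, factor each cyclic cover into covers of degree $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scc}]
We begin with a reduction used in \cite{MP,Klu}. The elements of $\pi$ representing essential simple closed curves lie in finitely many $\textnormal{Aut}(\pi)$-orbits \cite[Section 1.3]{FM}, and $\pi$ is residually a finite $r$-group. So some characteristic subgroup of $r$-power index contains none of them. Let $\theta$ be the corresponding quotient. Then $\cO_r=\pi\setminus\ker\theta$ contains all essential simple closed curves.

The cover $Y\to\Sigma$ from Lemma \ref{lmm:detector} has an $r$-group as its deck group, so it factors into cyclic covers of degree $r$. Continue it by the tower from Proposition \ref{prop:tower}, which gives (3). Every cover above $Y$ in this tower is inert for essential simple closed curves. Thus Lemma \ref{lmm:transfer} gives (1), and the number of components in (2) is at most the degree of $Y\to\Sigma$.
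\end{proof}

\subsection{Several primes and proof of Theorem \ref{thm:growth}}

Inertness survives a base change of coprime degree.

\begin{lemma}\label{lmm:base_change}
Let $R'\leq R\leq\pi$ define an inert cover of degree $r^k$. Suppose that $T\leq R$ contains a normal subgroup of $R$ of finite index prime to $r$. Then $T\cap R'\leq T$ defines an inert cover of degree $r^k$.
\end{lemma}

\begin{proof}
An elevation to $T$ has the form $\gamma^u$, where $\gamma$ is an elevation to $R$ and $u$ is prime to $r$. Since $\gamma$ acts on the cosets of $R'$ as an $r^k$-cycle, so does $\gamma^u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(2)]
Let $Y$ be the cover from Lemma \ref{lmm:detector}, with group $R$. For each prime $r$ dividing $|Q|$, Proposition \ref{prop:tower} gives a chain of subgroups $R_{r,j}\leq R$ of indices $r^j$, inert for $\cO_r$. Each step of the chain is normal of index $r$, so the normal core of $R_{r,j}$ in $R$ has $r$-power index.

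For $k\geq1$ put $j_r=\lfloor\log_rk\rfloor$, and let $Y_k$ correspond to $\bigcap_rR_{r,j_r}$. These covers form a tower with systole tending to infinity. The degree of $Y_k$ over $Y$ is $d=\prod_rr^{j_r}\leq k^\omega$.

Let $Y_{k,r}$ correspond to the same intersection with the prime $r$ left out. By Lemma \ref{lmm:base_change}, the cover $Y_k\to Y_{k,r}$ is inert for $\cO_r$. Also $r^{j_r}>k/r\geq d^{1/\omega}/r$. Hence Lemma \ref{lmm:transfer} gives
\[
\dim\tH_1^{\cO_r}(Y_k;\Q)\leq b_1(Y_{k,r})\leq b_1(Y)\,\frac{d}{r^{j_r}}\leq r\,b_1(Y)\,d^{1-1/\omega}.
\]
The space $\Hnk(Y_k;\Q)$ is the sum of these $\omega$ subspaces, and $d\leq D_k$.
\end{proof}

For the lower bound we use the theorems of Gasch\"utz \cite{Gas} and Chevalley--Weil \cite{CW} in the following form: if $K\triangleleft\pi$ has finite index, then $\tH_1(K;\Q)$ has the regular representation $\Q[\pi/K]$ as a direct summand.

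\begin{proof}[Proof of Theorem \ref{thm:growth}(1)]
Let $R=\pi_1Y$, and let $X=R\backslash\pi$ be the fibre. Choose a finite-index $K\triangleleft\pi$ contained in $R\cap\ker\theta$. After clearing denominators, we can find $w\in K$ whose class generates a summand $\Q[\pi/K]$ of $\tH_1(K;\Q)$. For $\xi\in X$, let $w_\xi\in\tH_1(Y;\Q)$ be the class of the closed lift of $w$ at $\xi$. The space $\tH_1(Y;\Q)$ consists of the $R/K$-coinvariants of $\tH_1(K;\Q)$, so the classes $w_\xi$ are linearly independent.

Let $x\notin\ker\theta$, and let $O\subseteq X$ be a cycle of $x$. Then $xw\notin\ker\theta$, and $O$ is also a cycle of $xw$. Subtracting the two corresponding elevations shows that
\begin{equation}\label{eq:cycle}
\sum_{\xi\in O}w_\xi\in\Hnk(Y;\Q).
\end{equation}

Write $D_{(r)}$ for the largest power of $r$ dividing $D$. Some prime $r$ dividing $|Q|$ satisfies $D_{(r)}\leq D^{1/\omega}$. Choose $x\notin\ker\theta$ whose image in $\pi/K$ has $r$-power order. Its cycle lengths on $X$ are powers of $r$ with sum $D$. So the length of a shortest cycle $O$ divides $D$, and $|O|\leq D_{(r)}$.

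The translates of $O$ under $\pi$ are cycles of conjugates of $x$, and they cover $X$. Choose among their indicator functions a basis of the space they span. The supports of the basis elements still cover $X$, so there are at least $D/|O|\geq D^{1-1/\omega}$ of them. By (\ref{eq:cycle}) they give that many independent classes in $\Hnk(Y;\Q)$.
\end{proof}

\subsection{Normal covers and proof of Theorem \ref{thm:normal}}

As in \cite{FH}, we use the fact that the class of an elevation $x^m$ is fixed by the deck transformation $x$. We will arrange that every $x\notin\ker\theta$ generates a subgroup of the deck group containing one of a bounded number of large cyclic groups.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Let $\Pi=\ker\theta$. Fix $s\geq1$ and, for the first two steps, a prime $r$ dividing $|Q|$.

\textbf{Step 1: an almost invariant function.} Put $U=(\Z/r^s)^\times$ and $\mu=\{t\in U\mid t^{|Q|}=1\}$. The group $U$ has a cyclic subgroup of index at most two, so $|\mu|\leq2|Q|$. Let $P\subseteq\tH_1(\Pi;\Z/r^s)$ be the set of vectors which are nonzero modulo $r$. The group $U$ acts freely on $P$, and commutes with the action of $Q$.

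In each orbit of $U\times Q$ on $P$ pick a vector $v_0$. In each $U$-orbit inside it, pick a representative of the form $\tau v_0$ with $\tau\in Q$. Let $e\colon P\to U$ be the $U$-equivariant function which equals $1$ on the representatives. For any $\sigma\in Q$ we can write $\sigma v_0=t\tau v_0$, where $\tau v_0$ is a representative and $t=e(\sigma v_0)$. Then $\tau^{-1}\sigma v_0=tv_0$, which forces $t\in\mu$. It follows that
\begin{equation}\label{eq:almost}
e(\sigma v)\in\mu\cdot e(v)\qquad\text{for all }\sigma\in Q,\ v\in P.
\end{equation}

\textbf{Step 2: few cyclic subgroups.} Let $(N,q,\phi)$ be an interpolant for $e$, with $N$ characteristic in $\Pi$. Define a homomorphism $\Psi$ from $N$ to the additive group of functions $\pi\to\Z/r^s$ by
\[
\Psi(w)(u)=\phi(uwu^{-1})\bmod r^s.
\]
Its kernel $K_r$ is normal in $\pi$ and contains $[N,N]N^{r^s}$. Thus $\Pi/K_r$ is a finite $r$-group.

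If $y\in\Pi$ is $r$-primitive, then $\Psi(y^q)(u)=e\big(\theta(u)[y]\big)$. By (\ref{eq:almost}), this is a unit multiple of a function which factors through $Q$ and takes values in $\mu$. So $y^q$ generates a subgroup of order $r^s$ in $\Pi/K_r$. As $y$ varies, at most $(2|Q|)^{|Q|}$ subgroups arise in this way.

\textbf{Step 3: the cover.} Let $Y$ correspond to $K=\bigcap_rK_r$, where $r$ runs over the primes dividing $|Q|$. Write $G=\pi/K$. By coprimality, $\Pi/K=\prod_r\Pi/K_r$. The subgroups found in Step 2 therefore form a family $\mathcal{C}$ of subgroups of $G$, each of order at least $2^s$, with
\[
|\mathcal{C}|\leq A:=|Q|\,(2|Q|)^{|Q|}.
\]

Let $x\notin\ker\theta$, let $m$ be the order of $\theta(x)$, and choose a prime $r$ dividing $m$. By Lemma \ref{lmm:primitive}, $y=x^m$ is $r$-primitive in $\Pi$. The subgroup of $\Pi/K$ generated by $y$ is the product of its projections to the factors, so it contains some $C\in\mathcal{C}$. Every power of $x$ lying in $K$ has its homology class fixed by $x$, and hence by $C$. This proves that
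\[
\Hnk(Y;\Q)\subseteq\sum_{C\in\mathcal{C}}\tH_1(Y;\Q)^C.
\]
Since $|\chi(Y/C)|\geq2$, each summand has dimension
\[
b_1(Y/C)\leq2+|\chi(Y/C)|\leq\frac{2|\chi(Y)|}{|C|}\leq2^{1-s}\,b_1(Y).
\]
The constant $A$ does not depend on $s$, so it suffices to choose $s$ with $2^{1-s}A<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cofinal}]
Enumerate the proper finite-index normal subgroups of $\pi$ as $M_1,M_2,\dots$, and put $Y_0=\Sigma$. Obtain $Y_k$ by applying Theorem \ref{thm:normal}, with $\varepsilon=1/k$, to the quotient $\theta_k$ with kernel $\pi_1Y_{k-1}\cap M_k$. Any fixed $\theta$ satisfies $\pi\setminus\ker\theta\subseteq\pi\setminus\ker\theta_k$ for large $k$, which gives the second limit. The first follows by taking the quotient $\theta$ from the proof of Theorem \ref{thm:scc}. For the last assertion, enumerate only the subgroups of $r$-power index.
\end{proof}

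For the lower bound in normal covers, let $a,b\in\pi$ be standard generators of an embedded one-holed torus in $\Sigma$. Let $c=[a,b]$ be its boundary.

\begin{lemma}\label{lmm:count}
In any cover $Y\to\Sigma$, each of $a,b,c$ has at most $\dim\Hscc(Y;\Q)$ elevations.
\end{lemma}

\begin{proof}
Let $x$ be one of these simple closed curves. Suppose that it has $E$ elevations, which cut $Y$ into $V$ pieces. Their span $L$ has dimension at least $E-V+1$, the first Betti number of the dual graph.

Since $g\geq2$, each component of $\Sigma\setminus x$ contains two simple closed curves crossing once. All crossings between their elevations have the same sign. So each of the $V$ pieces contains two elevations of simple closed curves with nonzero algebraic intersection number. These $2V$ classes span a subspace of dimension $2V$ on which the intersection form is nondegenerate. It is orthogonal to $L$, so it meets $L$ trivially. Hence $\dim\Hscc(Y;\Q)\geq E+V+1$.
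\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal_lower}]
Put $h=\dim\Hscc(Y;\Q)$, and regard $a,b,c$ as elements of the deck group. By Lemma \ref{lmm:count}, each of them generates a subgroup of index at most $h$. Thus $Z=\langle a\rangle\cap\langle b\rangle$ is a central subgroup of $B=\langle a,b\rangle$ of some index $m\leq h^2$. The group-theoretic transfer $B\to Z$ is given by $u\mapsto u^m$, and it kills commutators. So $c^m=1$, and $D\leq hm\leq h^3$.
\end{proof}

\section{Existence of interpolants}\label{sec:interpolants}

It remains to prove Propositions \ref{prop:free} and \ref{prop:surface}. We fix a prime $r$, and write $\Phi\Pi=[\Pi,\Pi]\Pi^r$ for the kernel of $\Pi\to\tH_1(\Pi;\F_r)$.

\subsection{Free groups and proof of Proposition \ref{prop:free}}

Let $F$ be free on $x_1,\dots,x_d$, and let $e$ be continuous and homogeneous. We treat three successively larger classes of functions. The first step is the argument of \cite{MP}, in the formulation through the Magnus embedding given in \cite{Klu}.

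\paragraph{Step 1: $\F_r$-valued functions on $\tH_1(F;\F_r)$.} Extend $e$ to $\F_r^d$ by $e(0)=0$. It is represented by a unique polynomial of degree at most $r-1$ in each variable. By homogeneity and uniqueness, every monomial that occurs has positive degree congruent to $1$ modulo $r-1$. Choose a power $q\geq d(r-1)$ of $r$. Increasing a positive exponent by $r-1$ does not change the values of a monomial. So $e$ is also represented by a homogeneous polynomial of degree $q$.

Let $I$ be the ideal generated by the variables in the ring $\F_r\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$ of non-commutative power series. Define $\rho\colon F\to1+I$ by $\rho(x_i)=1+X_i$. The subgroup $N=\rho^{-1}(1+I^q)$ is normal and has $r$-power index. If $x$ has homology class $(a_1,\dots,a_d)$, then
\[
\rho(x^q)=1+(\rho(x)-1)^q\equiv1+\Big(\sum_ia_iX_i\Big)^q\pmod{I^{q+1}}.
\]
In particular $x^q\in N$. The coefficient of $X_{i_1}\cdots X_{i_q}$ defines a homomorphism $N\to\F_r$, whose value on $x^q$ is $a_{i_1}\cdots a_{i_q}$. A suitable linear combination of these homomorphisms sends $x^q$ to $e(x)$ for all $x$. Lifting it to $\Z$ gives an interpolant.

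\paragraph{Step 2: all $\F_r$-valued functions.} Every normal subgroup of $r$-power index contains some iterate $\Phi^jF$. Choose $j\geq1$ so that $e(x)$ depends only on the image of $x$ in $G=F/N$, where $N=\Phi^jF$. Put $q=r^j$. All $q$-th powers lie in $N$. By Lemma \ref{lmm:primitive} and induction on $j$, every $r$-primitive $x$ has order exactly $q$ in $G$, and the class
\[
v(x)=[x^q]\in\tH_1(N;\F_r)
\]
is nonzero. The next lemma is a mod-$r$ relative of \cite[Proposition 2.1]{FH}.

\begin{lemma}\label{lmm:recover}
If $x,y$ are $r$-primitive and $v(x)=v(y)$, then $y=x^t$ in $G$ for some $t\equiv1\pmod r$.
\end{lemma}

\begin{proof}
Identify $\tH_1(N;\F_r)$ with the space of 1-cycles in the Cayley graph of $G$, and write $v=v(x)=v(y)$. The group $G$ acts freely on the edges of this graph. For a subgroup $B\leq G$ fixing $v$, define $\epsilon_B\in\F_r^d$ as follows. Its $i$-th coordinate is the sum of the coefficients of $v$ over a set of representatives of the $B$-orbits of edges labelled $x_i$. If $B'\leq B$, then $\epsilon_{B'}=[B:B']\,\epsilon_B$.

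The cycle $v$ is the sum of the $\langle x\rangle$-translates of the path spelling $x$. Hence $\epsilon_{\langle x\rangle}=[x]\in\tH_1(F;\F_r)$, and likewise $\epsilon_{\langle y\rangle}=[y]$. The subgroup $B=\langle x,y\rangle$ of $G$ fixes $v$, so
\[
0\neq[x]=[B:\langle x\rangle]\,\epsilon_B.
\]
This index is a power of $r$, so it equals $1$. The same applies to $y$. Therefore $\langle x\rangle=B=\langle y\rangle$ and $[x]=\epsilon_B=[y]$, which proves the lemma.
\end{proof}

By Lemma \ref{lmm:recover} and homogeneity, $e(x)=e'(v(x))$ for a well-defined function $e'$ on the image of $v$. We have $v(x^t)=tv(x)$, so this image is closed under multiplication by $\F_r^\times$, and $e'$ is homogeneous. Extend $e'$ by zero to the rest of $\tH_1(N;\F_r)$. Step 1, applied to the free group $N$, gives an interpolant $(N',q',\phi)$ for $e'$ with $N'$ characteristic in $N$. Then $(N',qq',\phi)$ is an interpolant for $e$.

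\paragraph{Step 3: values in $\Z/r^s$.} We use induction on $s$, the case $s=1$ being Step 2. Let $(N_1,q_1,\phi_1)$ be an interpolant for the reduction of $e$ modulo $r^{s-1}$. The error
\[
\delta(x)=\frac{e(x)-\phi_1(x^{q_1})}{r^{s-1}}\in\F_r
\]
is homogeneous. It is also continuous, because $\phi_1(x^{q_1})\bmod r^s$ depends only on the image of $x$ in the finite $r$-group $F/[N_1,N_1]N_1^{r^s}$. By Step 2 it has an interpolant $(N_2,q_2,\phi_2)$.

A homomorphism $N\to\Z$ is divisible by $r$ on $\Phi N$. So we can replace any interpolant $(N,q,\phi)$ by $(\Phi N,rq,\phi/r)$ without changing the integers $\phi(x^q)$. In this way we arrange that $q_1=q_2$. Then
\[
\big(N_1\cap N_2,\ q_1,\ \phi_1+r^{s-1}\phi_2\big)
\]
is an interpolant for $e$. This proves Proposition \ref{prop:free}.\qed

\subsection{Surface groups and proof of Proposition \ref{prop:surface}}

The cup product prevents the homology of a closed surface from factoring through a free quotient of its fundamental group. We remove this obstruction by passing to a homology cover.

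Let $\Pi=\pi_1S$, where $S$ is closed of genus $h\geq2$, and put $m=r^s$. Let $p\colon S'\to S$ be the cover with deck group $\tH_1(S;\Z/m)$, and write $\Pi'=\pi_1S'$.

\begin{lemma}\label{lmm:free_quotient}
There are a surjection $f\colon\Pi'\to F$ onto a free group of rank $2h$ and an identification $\tH_1(F;\Z/m)=\tH_1(\Pi;\Z/m)$, under which $[f(x^m)]=[x]$ for all $x\in\Pi$.
\end{lemma}

\begin{proof}
Take a basis $\alpha_1,\dots,\alpha_{2h}$ of $\tH^1(S;\Z)$. The classes $\beta_i=p^*\alpha_i/m$ are integral, and satisfy
\begin{equation}\label{eq:beta}
\beta_i(x^m)=\alpha_i(x)\qquad\text{for all }x\in\Pi.
\end{equation}
In particular they are linearly independent modulo $r$. Since $p$ has degree $m^{2h}$ and $h\geq2$,
\[
\langle\beta_i\cup\beta_j,[S']\rangle=m^{2h-2}\langle\alpha_i\cup\alpha_j,[S]\rangle\equiv0\pmod m.
\]
So the $\beta_i$ form a basis of an isotropic direct summand of $\tH^1(S';\Z/m)$. The symplectic Gram--Schmidt process over the local ring $\Z/m$ extends them to a symplectic basis.

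The mapping class group of $S'$ surjects onto the symplectic group over $\Z$, and hence onto the symplectic group over $\Z/m$ (see \cite[Chapter 6]{FM}). Thus there is a standard presentation $\Pi'=\langle u_j,v_j\mid\prod_j[u_j,v_j]\rangle$ with
\[
\beta_i(u_j)\equiv\delta_{ij},\qquad\beta_i(v_j)\equiv0\pmod m.
\]
Let $f$ kill all the $v_j$, and all the $u_j$ with $j>2h$. The quotient $F$ is free on $u_1,\dots,u_{2h}$. For $w\in\Pi'$, the coordinates of $[f(w)]\in\tH_1(F;\Z/m)$ are the numbers $\beta_i(w)$. The lemma now follows from (\ref{eq:beta}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
Using Lemma \ref{lmm:free_quotient}, regard $e$ as a function on the $r$-primitive elements of $F$. By Proposition \ref{prop:free} it has an interpolant $(N_F,q,\phi)$. Let $N$ be the intersection of the $\Pi$-conjugates of $f^{-1}(N_F)$. Each of these conjugates is normal of $r$-power index in $\Pi'$, and contains $x^{mq}$ for all $x\in\Pi$. So $N$ is normal of $r$-power index in $\Pi$, and contains all these powers too. For $r$-primitive $x$ we have
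\[
\phi\big(f(x^{mq})\big)=\phi\big(f(x^m)^q\big)\equiv e(x)\pmod{r^s}.
\]
Hence $(N,mq,\phi\circ f)$ is an interpolant for $e$.
\end{proof}

\section{Comments}\label{sec:comments}

Every power law between bounded and linear growth also occurs.

\begin{observation}
For each $0\leq\alpha<1$ there is a tower of covers of $\Sigma$, with systole tending to infinity, in which $\dim\Hscc$ lies between two positive constant multiples of $D^\alpha$, where $D$ is the degree.
\end{observation}

\begin{proof}
Let $S_k$ be the tower constructed for Theorem \ref{thm:scc} with $r=2$. It is inert above some level $k_0$. Let $Z_j\to\Sigma$ be the cyclic cover defined by the intersection number with $a$ modulo $3^j$. Let $W_{k,j}$ be the fibre product of $S_k$ and $Z_j$, which is connected of degree $2^k3^j$. The curve $a$ has at least $3^j$ elevations to it. For $k\geq k_0$, Lemmas \ref{lmm:count}, \ref{lmm:base_change} and \ref{lmm:transfer} give
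\[
3^j\leq\dim\Hscc(W_{k,j};\Q)\leq b_1(W_{k_0,j})\leq3^j\,b_1(S_{k_0}).
\]
Now take $j=\big\lfloor\frac{\alpha}{1-\alpha}\,k\log_32\big\rfloor$.
\end{proof}

Theorems \ref{thm:scc} and \ref{thm:growth} determine the slowest growth among all covers. We have not determined it among normal covers. There, Proposition \ref{prop:normal_lower} and Corollary \ref{cor:cofinal} only place it between $D^{1/3}$ and $o(D)$.

\begin{question}
For a given $\Sigma$, are there $\delta>0$ and normal covers $Y\to\Sigma$ of arbitrarily large degree $D$ with $\dim\Hscc(Y;\Q)\leq D^{1-\delta}$?
\end{question}

\end{document}
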